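\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hdim}{\dim_{\mathsf{H}}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Densities of non-homogeneous self-similar measures]{Absolute continuity and $L^q$ densities of non-homogeneous self-similar measures}
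\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a non-degenerate real-analytic family of self-similar iterated function systems on the line, in which all contraction ratios and translations may vary. We prove that, outside a single set of parameters of co-dimension at least one, every self-similar measure of similarity dimension greater than one is absolutely continuous, and we determine exactly which $L^q$ spaces, $1<q<\infty$, contain its density. This removes the homogeneity assumption from a theorem of Shmerkin and Solomyak, and settles the case of varying ratios left open by K\"aenm\"aki and Orponen. We also show that, under exponential separation, power Fourier decay alone implies absolute continuity if the $L^2$ similarity dimension exceeds one.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

A self-similar measure on the line whose similarity dimension exceeds one is expected to be absolutely continuous, unless its parameters satisfy some arithmetic coincidence. The model case is the Bernoulli convolution, the law of $\sum_n\pm\lambda^n$ with independent fair signs, for $\lambda\in(1/2,1)$. It is singular if $1/\lambda$ is a Pisot number \cite{Erdos39}, it has an $L^2$ density for almost every $\lambda$ \cite{So95}, and the singular parameters form a set of Hausdorff dimension zero \cite{Sh14}. Shmerkin and Solomyak \cite[Theorem A]{SS16} extended the last result to analytic families of \emph{homogeneous} systems, those in which all maps have the same contraction ratio. Off a set of co-dimension one they obtained a density in $L^q$ for some unspecified $q>1$. Shmerkin \cite[Section 9]{Sh19} later found the optimal range of $q$, up to its endpoint, again for homogeneous systems.

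Homogeneity makes the measure an infinite convolution, and much less is known without it. Saglietti, Shmerkin and Solomyak \cite{SSS18} proved absolute continuity for Lebesgue almost every super-critical vector of ratios, with translations and weights fixed. K\"aenm\"aki and Orponen \cite{KO23} obtained a zero-dimensional exceptional set in one-parameter families with fixed ratios and fixed weights, and recorded that the case of varying ratios remains open. In both results the exceptional set may depend on the weights, and no range of integrability is obtained. Recently Kittle and Kogler \cite{KKLp} showed that any absolutely continuous self-similar measure has a density in $L^q$ for some $q>1$. The exact overlaps conjecture on the line has also been proved \cite{OpenAI,KKEO}; this determines the dimension, but does not decide absolute continuity.

In this article we treat arbitrary self-similar systems on the line, and obtain:
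\begin{enumerate}
\item absolute continuity off a set of co-dimension one that does not depend on the weights;
\item the exact range of $q$ for which the density is in $L^q$, with fractional smoothness throughout that range;
\item a criterion for absolute continuity which applies to an individual measure.
\end{enumerate}

We first fix terminology. An \emph{iterated function system} (IFS) is a tuple $\Phi=(f_i)_{i\in[m]}$, where $[m]=\{1,\dots,m\}$, $m\ge2$, and $f_i(x)=r_ix+a_i$ with $0<|r_i|<1$ and $a_i\in\R$. We write $x_i$ for the fixed point of $f_i$. For a word $w=w_1\cdots w_n$ we put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$ and $r_w=r_{w_1}\cdots r_{w_n}$. The \emph{coding map} is $\Pi(\iii)=\lim_n f_{i_1\cdots i_n}(0)$, $\iii\in[m]^\N$. Probability vectors $p=(p_i)_{i\in[m]}$ always have positive entries. The \emph{self-similar measure} $\mu(\Phi,p)$ is the image of $p^\N$ under $\Pi$, and its \emph{similarity dimension} is
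\[
s(\Phi,p)=\frac h\chi,\qquad h=-\sum_i p_i\log p_i,\qquad \chi=-\sum_ip_i\log|r_i|.
\]
If $s(\Phi,p)<1$ the measure is singular. A measure $\mu$ has \emph{power Fourier decay} if $|\wh\mu(\xi)|=O(|\xi|^{-\alpha})$ for some $\alpha>0$.

\subsection{Parametrized families of self-similar measures}

Our main result has the same non-degeneracy hypothesis as \cite[Theorem A]{SS16}.

\begin{mainthm}\label{A}
Let $U\subset\R^\ell$ be open and connected, and let $\Phi_u=(r_i(u)x+a_i(u))_{i\in[m]}$ be an IFS whose coefficients are real-analytic in $u\in U$, with coding map $\Pi_u$. Assume that for any two distinct $\iii,\jjj\in[m]^\N$ there is $u\in U$ with $\Pi_u(\iii)\ne\Pi_u(\jjj)$.

Then there is $E\subset U$ with $\hdim E\le\ell-1$ such that, for every $u\in U\setminus E$ and every $p$ with $s(\Phi_u,p)>1$, the measure $\mu=\mu(\Phi_u,p)$ has the following properties, where $r_i=r_i(u)$.
\begin{enumerate}[\upshape(i)]
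\item $\mu$ is absolutely continuous and has power Fourier decay.
\item For $1<q<\infty$, the density $g$ of $\mu$ is in $L^q$ if and only if
\begin{equation}\label{Sq}
\sum_{i}p_i^q\,|r_i|^{1-q}<1.
\end{equation}
In that case $\|g(\cdot+y)-g\|_q=O(|y|^\beta)$ for some $\beta=\beta(u,p,q)>0$.
\item If $\sum_i(p_i/r_i)^2<1$, then $g$ is H\"older continuous.
\end{enumerate}
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The sum in \eqref{Sq} equals $1$ at $q=1$, where its derivative is $\chi-h<0$. So \eqref{Sq} holds for $q$ near $1$, and the case $r_1=\dots=r_m$ contains \cite[Theorem A]{SS16}.
\item The bound $\ell-1$ cannot be lowered: take Bernoulli convolutions with $\ell-1$ idle parameters.
\item With $\ell=1$, the theorem applies to the orthogonal projections of any strongly separated planar system of homotheties. Absolute continuity off a zero-dimensional set of directions was proved in \cite{KO23}, for fixed $p$ and under a weaker separation condition.
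\item We do not claim that the threshold in (iii) is optimal. For Bernoulli convolutions it is the familiar $\lambda>2^{-1/2}$.
\end{enumerate}
\end{rems}

Since $E$ does not depend on $p$, the weights may vary with the parameter. The most important instance is the \emph{natural measure}, with weights $|r_i|^s$, where $\sum_i|r_i|^s=1$. As noted in \cite[Section 10.4]{BSSS}, the result of \cite{SSS18} gives no information about it.

\begin{cor}\label{natural}
Fix distinct $a_1,\dots,a_m\in\R$. There is $E\subset(0,1)^m$ with $\hdim E\le m-1$ such that, for $r\notin E$, all super-critical self-similar measures of $(r_ix+a_i)_{i\in[m]}$ satisfy {\upshape(i)--(iii)}. In particular, for such $r$, the natural measure has a density in $L^q$ for all finite $q$ if $\sum_ir_i>1$, and a H\"older continuous density if $\sum_ir_i^2>1$.
\end{cor}

\subsection{Exponentially separated systems}

Following Hochman \cite{Ho14}, put
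\[
\sep_n(\Phi)=\min\{|f_w(0)-f_{w'}(0)|:\ w\ne w'\in[m]^n,\ r_w=r_{w'}\},
\]
and call $\Phi$ \emph{exponentially separated} if there is $c>0$ with $\sep_n(\Phi)\ge c^n$ for infinitely many $n$. Such a system has distinct fixed points. When $x_1\neq x_2$, the system is determined up to affine conjugacy by its \emph{moduli}
\[
\mathbf m(\Phi)=\Big(r_1,\dots,r_m,\frac{x_3-x_1}{x_2-x_1},\dots,\frac{x_m-x_1}{x_2-x_1}\Big)\in\R^{2m-2}.
\]
Theorem \ref{A} is deduced from the next result, which shows that among exponentially separated systems the exceptions are zero-dimensional.

\begin{mainthm}\label{B}
For each $m\ge2$ there is $\cE_m\subset\R^{2m-2}$ with $\hdim\cE_m=0$ such that the following holds. If $\Phi$ is exponentially separated and $\mathbf m(\Phi)\notin\cE_m$, then $\mu(\Phi,p)$ satisfies {\upshape(i)--(iii)} for every $p$ with $s(\Phi,p)>1$.
\end{mainthm}

The set $\cE_m$ is not explicit. Our last result has no exceptional set.

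\begin{mainthm}\label{C}
Let $\Phi$ be exponentially separated, and suppose that $\sum_ip_i^2/|r_i|<1$. If $\mu(\Phi,p)$ has power Fourier decay, then it satisfies {\upshape(i)--(iii)}. In particular it has an $L^2$ density.
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The condition on $p$ holds for every super-critical natural measure, including the Bernoulli convolutions with $\lambda>1/2$. The criteria in \cite{Sh14,SS16,Sh19} ask for Fourier decay of an auxiliary convolution factor; here it is required only of the measure itself.
\item Fourier decay cannot be omitted. Some projections of the natural measure on the Sierpi\'nski carpet are singular although exponentially separated; see \cite{SV19} and \cite[Section 1.3]{KO23}.
\item We do not know whether Theorem \ref{C} holds assuming only $s(\Phi,p)>1$, or whether absence of exact overlaps suffices in Theorems \ref{B} and \ref{C}.
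\end{enumerate}
\end{rems}

\subsection{Strategy of proofs}

The idea of playing full dimension after deleting digits against Fourier decay is due to Shmerkin \cite{Sh14}. The representation of $\mu$ as an average of convolutions $\mu_\omega$, obtained by conditioning on the letter counts in blocks, comes from \cite{GSSY16}. In \cite{SSS18,KO23} almost every $\mu_\omega$ is shown to be absolutely continuous, and Fubini's theorem is applied. We never prove that an individual $\mu_\omega$ is absolutely continuous, and estimate the average directly.
\begin{enumerate}
\item Off a zero-dimensional set of moduli, the \emph{mean} of $|\wh\mu_\omega(\xi)|$ over $\omega$ has power decay, with an exponent independent of the block length (Section \ref{secEK}).
\item For a fixed $\theta<1$, most $\omega$ satisfy $\int_{-T}^T|\wh\mu_\omega|^{2\theta}=O(T^\e)$, where $\e\to0$ as the block length grows (Section \ref{secInt}). To see this we delete blocks in several overlapping ways and take a geometric mean, as in the inequalities of Loomis--Whitney and Shearer. Each factor is dominated by an ordinary self-similar measure, to which Shmerkin's theorem on $L^q$ dimensions applies. That theorem is the only deep result we use.
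\item The bound in (2) is convex when $\theta\ge1/2$, so it passes to averages. The spare exponent $2-2\theta$ is spent on (1). This gives geometric decay of the Littlewood--Paley pieces of $\mu$ in $L^1$, and interpolation gives the range of $q$ (Section \ref{secCrit}). Such $L^1$ estimates are also used, with different mechanisms, in \cite{ARW,JS}.
\end{enumerate}

\section{Notation and preliminaries}

\subsection{Notation}

Logarithms are natural, $\|t\|$ is the distance from $t\in\R$ to $\Z$, and $\wh\mu(\xi)=\int e^{-2\pi ix\xi}d\mu(x)$. Constants in the $O$ notation never depend on the frequency or scale variables $\xi,T,j,n$, nor on $\omega$. We write $p_w=p_{w_1}\cdots p_{w_n}$, $p_-=\min p_i$, $r_-=\min|r_i|$ and $r_+=\max|r_i|$. With $R=\max|a_i|/(1-r_+)$, each $f_i$ maps $[-R,R]$ into itself. Hence
\begin{equation}\label{approx}
|\Pi(\iii)-f_{i_1\cdots i_n}(0)|\le R\,r_+^n.
\end{equation}

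\subsection{Separation and $L^q$ dimensions}

If $r_w=r_{w'}$, then $f_w-f_{w'}$ is a constant, and this constant is unchanged when the same letter is appended to both words. Thus $\sep_n$ is non-increasing in $n$. It follows that if $\Phi$ is exponentially separated, so is $(f_w)_{w\in W}$ for any $N$ and any $W\subset[m]^N$ with $|W|\geq2$. Indeed, if $\sep_k(\Phi)\ge c^k$ with $c<1$ and $n=\lfloor k/N\rfloor\ge1$, then $\sep_{Nn}(\Phi)\ge c^{2Nn}$. It also follows that the $x_i$ are distinct, since $x_i=x_j$ with $i\ne j$ would give $\sep_2=0$.

Let $\mathcal D_j$ be the family of dyadic intervals of length $2^{-j}$. We need the following case of \cite[Theorem 6.6]{Sh19}.

\begin{thm}[Shmerkin]\label{Lq}
Let $\Phi$ be exponentially separated, let $q>1$, and assume \eqref{Sq}. Then $\mu=\mu(\Phi,p)$ has $L^q$ dimension $1$. That is, for every $\eta>0$,
\[
\sum_{I\in\mathcal D_j}\mu(I)^q=O(2^{-j(q-1-\eta)}).
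\]
\end{thm}

For $q=2$ this gives $(\mu\times\mu)\{|x-y|\le\rho\}=O(\rho^{1-\eta})$ as $\rho\to0$.

\subsection{Self-similar measures as averages of convolutions}\label{patterns}

The \emph{type} of a word is the vector counting the occurrences of each letter. Let $L$ be an even integer. Cut a word of length $L^2$ into $L$ \emph{blocks} of length $L$, and call the ordered list of their types the \emph{pattern} of the word. The set $\cS=\cS_L$ of patterns satisfies
\begin{equation}\label{countS}
|\cS|\le(L+1)^{mL}.
\end{equation}
Let $W_\sigma$ be the set of words with pattern $\sigma$, and let $N_\sigma=|W_\sigma|$. On $W_\sigma$ the numbers $r_w,p_w$ take constant values $r_\sigma,p_\sigma$. The probability of $\sigma$ is $P(\sigma)=N_\sigma p_\sigma$.

For $\omega=(\sigma_1,\dots,\sigma_n)\in\cS^n$ put $P(\omega)=\prod_bP(\sigma_b)$, and let $\mu_\omega$ be the law of $f_w(0)$ for $w$ uniform in $W_{\sigma_1}\times\dots\times W_{\sigma_n}$. Then
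\[
\mu^{(n)}:=\sum_{\omega\in\cS^n}P(\omega)\mu_\omega
\]
is the law of $f_w(0)$ when the $nL^2$ letters of $w$ are independent with law $p$. If $v_1,\dots,v_{nL}$ are the blocks of $w$, then
\begin{equation}\label{conv}
f_w(0)=\sum_{b=1}^{nL}r_{v_1}\cdots r_{v_{b-1}}f_{v_b}(0).
\end{equation}
Given $\omega$, the blocks are independent and their ratios are deterministic. So $\mu_\omega$ is a convolution of $nL$ measures, one for each block.

\begin{lemma}\label{LLN}
If $\theta>0$ and $\theta h>\chi$, there is $c>0$ such that $P\{\sigma\in\cS_L:N_\sigma^\theta|r_\sigma|\ge e^{cL^2}\}\to1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Fix $\e>0$. By the law of large numbers, with probability tending to one we have $p_\sigma\le e^{-(h-\e)L^2}$ and $|r_\sigma|\ge e^{-(\chi+\e)L^2}$. By \eqref{countS}, with probability tending to one also $P(\sigma)\ge e^{-\e L^2}$. On these events $N_\sigma\ge e^{(h-2\e)L^2}$. Now take $\e$ small.
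\end{proof}

\subsection{A majorant for the Fourier transforms}

Let $\Gamma=[m]^2$. For $\gamma=(i,j)\in\Gamma$ put
\[
\lambda_\gamma=r_ir_j,\qquad d_\gamma=f_{ij}(0)-f_{ji}(0)=(1-r_i)(1-r_j)(x_i-x_j).
\]
Let $\gamma_1,\gamma_2,\dots$ be independent, taking the value $(i,j)$ with probability $p_ip_j$, and define
\[
\phi_b(\xi)=|\cos(\pi\xi\lambda_{\gamma_1}\cdots\lambda_{\gamma_{b-1}}d_{\gamma_b})|,\qquad \Psi(\xi)=\EE\prod_{b=1}^\infty\phi_b(\xi).
\]
Note that $\Psi$ does not involve $L$.

\begin{lemma}\label{major}
For every even $L$ and all $n,\xi$,
\[
\sum_{\omega\in\cS^n}P(\omega)|\wh\mu_\omega(\xi)|\le\EE\prod_{b=1}^{nL^2/2}\phi_b(\xi).
\]
In particular $|\wh\mu|\le\Psi$.
\end{lemma}

\begin{proof}
Write the random word $w$ as a sequence of pairs $\gamma_b$, and let $\mathcal G$ be the $\sigma$-algebra generated by the corresponding unordered pairs. Given $\mathcal G$, the orders within the pairs are independent and equally likely, and the $\lambda_{\gamma_b}$ are deterministic. Expanding $f_w(0)$ over pairs as in \eqref{conv}, we get $|\EE(e^{-2\pi i\xi f_w(0)}\mid\mathcal G)|=\prod_{b\le nL^2/2}\phi_b(\xi)$. Since $L$ is even, $\omega$ is $\mathcal G$-measurable. The inequality follows from the tower property. For the last claim let $n\to\infty$.
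\end{proof}

\section{An averaged Erd\H{o}s--Kahane argument}\label{secEK}

The goal of this section is the following proposition.

\begin{prop}\label{EK}
There is $\cE_m\subset\R^{2m-2}$ with $\hdim\cE_m=0$ such that, if $x_1\ne x_2$ and $\mathbf m(\Phi)\notin\cE_m$, then for every $p$ there is $\alpha>0$ with $\Psi(\xi)=O(|\xi|^{-\alpha})$.
\end{prop}

The method goes back to Erd\H{o}s \cite{Erdos40} and Kahane \cite{Ka71}. Solomyak \cite{So21} adapted it to the random walk of contraction ratios, and proved power decay of $\wh\mu$ off a zero-dimensional set of ratio vectors. Proposition \ref{EK} is a variant of his result, for $\Psi$ and for ratios and translations jointly. We count bad parameters along each path of the walk, and then take a first moment over paths.

Let $\gamma_*=(2,1)$. For an integer $M\ge2$, let $H_M$ be the set of vectors $v=(\lambda_\gamma,t_\gamma)_{\gamma\in\Gamma}\in\R^{2m^2}$ with
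\[
1/M\le|\lambda_\gamma|\le1-1/M,\qquad|t_\gamma|\le M,\qquad t_{\gamma_*}=1.
\]
Given $c>0$, call $Y\in\R$ \emph{resonant} for $v$ if $\|zY\|\le c$ for every coordinate $z$ of $v$. For $\delta\in(0,1/2)$ and $\bar\gamma=(\gamma_1,\dots,\gamma_n)\in\Gamma^n$, let $B(\bar\gamma)$ be the set of $v\in H_M$ for which there is $Y_0\in\R$ such that the numbers $Y_b=Y_0\lambda_{\gamma_1}\cdots\lambda_{\gamma_b}$ satisfy:
\[
M\le|Y_n|\le M^2,\quad\text{and at most $\delta n$ of $Y_0,\dots,Y_{n-1}$ are non-resonant.}
\]
Let $\mathcal Q_n$ be a grid of cubes of side $(1-1/M)^n$ in $\R^{2m^2}$.

\begin{lemma}\label{comb}
There are $c\in(0,1/2)$ and $C$, depending only on $M$ and $m$, such that every $B(\bar\gamma)$ with $\bar\gamma\in\Gamma^n$ meets at most $C\exp(C\delta\log(1/\delta)\,n)$ cubes of $\mathcal Q_n$.
\end{lemma}

\begin{proof}
Implicit constants depend only on $M$ and $m$. Let $v\in B(\bar\gamma)$, with $Y_b$ as above. Let $K_b$ be an integer vector nearest to $Y_bv$, and let $e_b\le1/2$ be their distance in the maximum norm. We write $K_b[z]$ for the entry in the position of the coordinate $z$, and $K_b[1]$ for the entry in the position of $t_{\gamma_*}$.

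For $1\le b\le n$ and each coordinate $z$,
\[
zY_{b-1}=F(zY_b,\,Y_b,\,\lambda_{\gamma_b}Y_b),\qquad F(y_1,y_2,y_3)=y_1y_2/y_3.
\]
We have $|\lambda_{\gamma_b}Y_b|\ge|Y_b|/M\ge1$. So the partial derivatives of $F$ are $O(1)$ within distance $1/2$ of this point, and
\[
\Big|K_{b-1}[z]-\frac{K_b[z]\,K_b[1]}{K_b[\lambda_{\gamma_b}]}\Big|\le e_{b-1}+C_1e_b,\qquad C_1=O(1).
\]
Choose $c$ with $(1+C_1)c<1/2$. Then $K_b$ leaves $O(1)$ possibilities for $K_{b-1}$, and it determines $K_{b-1}$ when $Y_b$ and $Y_{b-1}$ are both resonant.

There are $O(1)$ choices for $K_n$, and $\exp(O(\delta\log(1/\delta)n))$ choices for the set of non-resonant indices in $\{0,\dots,n-1\}$. Given this set, all but at most $2\delta n+1$ of the steps from $K_n$ to $K_0$ are determined. So there are $O(1)\exp(O(\delta\log(1/\delta)n))$ possibilities for $K_0$. Finally $v$ is within $O(1/|Y_0|)=O((1-1/M)^n)$ of $K_0/K_0[1]$.
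\end{proof}

\begin{proof}[Proof of Proposition \ref{EK}]
\emph{The exceptional set.} For $\bar\gamma\in\Gamma^n$, let $\rho(\bar\gamma)$ be the reciprocal of the number of distinct rearrangements of $\bar\gamma$. All rearrangements have the same probability, so $\PP(\bar\gamma)\le\rho(\bar\gamma)$ whatever $p$ is. Moreover $\sum_{\bar\gamma}\rho(\bar\gamma)\le(n+1)^{m^2}$. With $c$ as in Lemma \ref{comb}, set
\[
E_{M,\delta,n}=\Big\{v\in H_M:\sum_{\bar\gamma\in\Gamma^n:\,v\in B(\bar\gamma)}\rho(\bar\gamma)\ge e^{-\delta n}\Big\}.
\]
If $Q\in\mathcal Q_n$ meets this set, the words $\bar\gamma$ with $B(\bar\gamma)\cap Q\neq\varnothing$ have total $\rho$-weight at least $e^{-\delta n}$. Summing over $Q$ and using the lemma, the number of such cubes is at most
\[
e^{\delta n}(n+1)^{m^2}\,C\exp(C\delta\log(1/\delta)n).
\]
Hence $\hdim(\limsup_nE_{M,\delta,n})=O_{M,m}(\delta\log(1/\delta))$, and
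\[
\mathcal B=\bigcup_{M\ge2}\ \bigcap_{0<\delta<1/2}\ \limsup_nE_{M,\delta,n}
\]
has Hausdorff dimension zero.

To an IFS with $x_1\ne x_2$ attach $v(\Phi)=(\lambda_\gamma,d_\gamma/d_{\gamma_*})_{\gamma\in\Gamma}$, which depends only on $\mathbf m(\Phi)$. Conversely,
\[
r_i=\pm\sqrt{\lambda_{(i,i)}},\qquad\frac{x_k-x_1}{x_2-x_1}=t_{(k,1)}\frac{1-r_2}{1-r_k}.
\]
So the moduli are recovered from $v(\Phi)$ by one of finitely many locally Lipschitz maps. Therefore $\cE_m=\{\mathbf m(\Phi):v(\Phi)\in\mathcal B\}$ has dimension zero.

\emph{Decay of $\Psi$.} Suppose $v=v(\Phi)\notin\mathcal B$, and fix $p$. Choose $M$ with $v\in H_M$. There is $\delta$ such that $v\notin E_{M,\delta,n}$ for all large $n$. For large $|\xi|$, consider the random sequence $Y_b=\xi d_{\gamma_*}\lambda_{\gamma_1}\cdots\lambda_{\gamma_b}$, so that $\phi_b=|\cos(\pi t_{\gamma_b}Y_{b-1})|$. Let $N$ be the last index with $|Y_N|\ge M$. Then $|Y_N|\le M^2$, and
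\[
N\ge n_1:=\log|Y_0|/\log M-2.
\]
Let $X_b$ be the indicator of the event that $Y_b$ is non-resonant, and let $\mathcal A$ be the event $\sum_{0\le b<N}X_b\le\delta N$. On $\mathcal A\cap\{N=n\}$ we have $v\in B(\gamma_1,\dots,\gamma_n)$. Consequently
\begin{equation}\label{PA}
\PP(\mathcal A)\le\sum_{n\ge n_1}e^{-\delta n}=O(e^{-\delta n_1}).
\end{equation}

Suppose that $X_b=1$. If $\|t_\gamma Y_b\|>c$ for some $\gamma$, then $\gamma_{b+1}=\gamma$ forces $\phi_{b+1}\le\cos\pi c$. Otherwise $\|\lambda_\gamma Y_b\|>c$ for some $\gamma$, and $(\gamma_{b+1},\gamma_{b+2})=(\gamma,\gamma_*)$ forces $\phi_{b+2}\le\cos\pi c$. Thus, with $\tau=1-p_-^4(1-\cos\pi c)\in(0,1)$, we always have
\[
\EE(\phi_{b+1}\phi_{b+2}\mid\gamma_1,\dots,\gamma_b)\le\tau^{X_b}.
\]
Let $J$ be a deterministic upper bound for $N$. For $\iota\in\{0,1\}$, successive conditioning shows that
\[
Z_\iota=\prod_{0\le b<J,\ b\equiv\iota\ (\mathrm{mod}\ 2)}\phi_{b+1}\phi_{b+2}\,\tau^{-X_b}
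\]
has mean at most $1$. Outside $\mathcal A$, one parity class contains more than $\delta n_1/2$ indices $b<J$ with $X_b=1$. There we have $\prod_b\phi_b\le\tau^{\delta n_1/2}(Z_0+Z_1)$. Hence $\Psi(\xi)\le\PP(\mathcal A)+2\tau^{\delta n_1/2}$, which by \eqref{PA} is $O(|\xi|^{-\alpha})$ for some $\alpha>0$.
\end{proof}

\section{Integrability of Fourier transforms below the exponent two}\label{secInt}

Throughout this section $\Phi$ is exponentially separated, and $\theta\in(0,1)$ is a rational number with $\theta h>\chi$. Put
\[
A=1+1/\theta,\qquad C_0=A/\log(1/r_+).
\]
Given $L$ and $T\ge2$, let $n=n(L,T)$ be the least integer with $r_+^{nL^2}\le T^{-A}$. Thus
\begin{equation}\label{nT}
C_0\log T\le nL^2\le C_0\log T+L^2.
\end{equation}
For $\sigma\in\cS$ and $\omega=(\sigma_1,\dots,\sigma_n)$ define
\[
\kappa(\sigma)=\max\big(1,\,N_\sigma^{-\theta}|r_\sigma|^{-1}\big),\qquad\kappa(\omega)=\prod_b\kappa(\sigma_b).
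\]

\begin{prop}\label{key}
For every $\e>0$ and every sufficiently large even $L$ there is $C$ such that, for all $T\ge2$ and all $\omega\in\cS^{n(L,T)}$,
\[
\int_{-T}^T|\wh\mu_\omega(\xi)|^{2\theta}\,d\xi\le C\,T^\e\,\kappa(\omega).
\]
\end{prop}

\begin{proof}
Write $\theta=k/D$ with positive integers $k<D$.

\emph{Step 1: deleting blocks.} Fix $\sigma\in\cS$. Give each of its $L$ blocks a weight, namely the logarithm of the number of words of that type. The weights lie in $[0,L\log m]$ and sum to $\log N_\sigma$. Colour the blocks with elements of $\Z/D\Z$, assigning each block in turn to a colour of currently smallest total weight. The totals then differ by at most $L\log m$, so each is at least $D^{-1}\log N_\sigma-L\log m$.

For $j\in\Z/D\Z$, call a block \emph{$j$-free} if its colour lies in $\{j+1,\dots,j+k\}$. Let $W_\sigma^j\subset W_\sigma$ consist of the words in which every block that is not $j$-free is the lexicographically first word of its type. Then
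\begin{equation}\label{Wj}
|W_\sigma^j|\ge N_\sigma^\theta\,m^{-DL}.
\end{equation}
Let $\nu_{\omega,j}$ be the law of $f_w(0)$ for $w$ uniform in $W^j_{\sigma_1}\times\dots\times W^j_{\sigma_n}$. It is obtained from the convolution \eqref{conv} by replacing the factors that are not $j$-free by point masses. Each block is $j$-free for exactly $k$ values of $j$, so $\prod_j|\wh\nu_{\omega,j}|=|\wh\mu_\omega|^k$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{AMGM}
|\wh\mu_\omega|^{2\theta}=\prod_j|\wh\nu_{\omega,j}|^{2/D}\le\frac1D\sum_j|\wh\nu_{\omega,j}|^2.
\end{equation}
It remains to bound $\int_{-T}^T|\wh\nu_{\omega,j}|^2$ for a fixed $j$.

\emph{Step 2: an auxiliary self-similar measure.} Put $M_\sigma=|W^j_\sigma|\,|r_\sigma|$. By Lemma \ref{LLN} and \eqref{Wj}, if $L$ is large there is a pattern $\sigma_*$ with $M_{\sigma_*}\ge2$. Define
\[
V(\sigma_*)=1,\qquad V(\sigma)=\frac{\min(1,M_\sigma)^{1/2}}{2|\cS|}\quad(\sigma\ne\sigma_*).
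\]
The sum of the $V(\sigma)$ lies in $[1,3/2]$. Let $Q$ be the probability vector on $\cS$ proportional to $V$.

Consider the IFS $(f_w)$, $w\in\bigcup_\sigma W_\sigma^j$, and give $w\in W^j_\sigma$ the probability $Q(\sigma)/|W_\sigma^j|$. This system is exponentially separated. Its sum \eqref{Sq} for $q=2$ is
\[
\sum_\sigma\frac{Q(\sigma)^2}{M_\sigma}\le\frac12+\frac1{4|\cS|}<1.
\]
By Theorem \ref{Lq}, its self-similar measure $\nu$ satisfies
\begin{equation}\label{pair}
(\nu\times\nu)\{|x-y|\le(1+2R)/T\}=O(T^{-1+\e/2}).
\end{equation}
The measure $\nu$ depends on $L$ and $j$, but not on $T$ or $\omega$.

\emph{Step 3: domination.} Sample a point from $\nu$ by sampling its coding. With probability $Q(\omega)=\prod_bQ(\sigma_b)$, the first $n$ symbols have the patterns prescribed by $\omega$. Conditionally on this, they form a uniform element $w$ of $\prod_bW^j_{\sigma_b}$. By \eqref{approx}, the sampled point is within $R/T$ of $f_w(0)$. Applying this to two independent points and using \eqref{pair}, we obtain
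\[
Q(\omega)^2\,(\nu_{\omega,j}\times\nu_{\omega,j})\{|x-y|\le1/T\}=O(T^{-1+\e/2}).
\]
The function $\Lambda(x)=\max(0,1-2|x|)$ has a non-negative Fourier transform which is bounded away from zero on $[-1,1]$. For any probability measure $\zeta$,
\[
\int\wh\Lambda(\xi/T)|\wh\zeta(\xi)|^2\,d\xi=T\iint\Lambda(T(x-y))\,d\zeta(x)\,d\zeta(y).
\]
Therefore
\[
\int_{-T}^T|\wh\nu_{\omega,j}|^2=O\big(T^{\e/2}Q(\omega)^{-2}\big).
\]
Finally, by \eqref{Wj},
\[
Q(\sigma)^{-2}\le9|\cS|^2\max(1,1/M_\sigma)\le9|\cS|^2m^{DL}\kappa(\sigma).
\]
By \eqref{countS}, $\log(9|\cS|^2m^{DL})\le C_2L\log L$, with $C_2$ depending only on $m$ and $D$. By \eqref{nT},
\[
(9|\cS|^2m^{DL})^n=O_L\big(T^{C_0C_2(\log L)/L}\big),
\]
which is $O_L(T^{\e/2})$ if $L$ is large. Together with \eqref{AMGM}, this completes the proof.
\end{proof}

Under a stronger condition on the weights, the factor $\kappa(\omega)$ is compensated by the probability of $\omega$.

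\begin{cor}\label{Lt}
Let $\Phi$ be exponentially separated, let $0<t\le2$, and suppose that $\sum_ip_i^2|r_i|^{-2/t}<1$. If $\mu=\mu(\Phi,p)$ has power Fourier decay, then for some $\beta>0$,
\[
\int_{T/4\le|\xi|\le T}|\wh\mu(\xi)|^t\,d\xi=O(T^{-\beta}).
\]
\end{cor}

\begin{proof}
Choose a rational $\theta\in(0,t/2)$ with $\sum_ip_i^2|r_i|^{-1/\theta}<1$. By Jensen's inequality the logarithm of this sum is at least $\chi/\theta-h$, so $\theta h>\chi$. For each pattern,
\[
P(\sigma)^{2\theta}N_\sigma^{-\theta}|r_\sigma|^{-1}=\big(N_\sigma p_\sigma^2|r_\sigma|^{-1/\theta}\big)^\theta\le\Big(\sum_ip_i^2|r_i|^{-1/\theta}\Big)^{\theta L^2}<1.
\]
Hence $P(\omega)^{2\theta}\kappa(\omega)\le1$ for every $\omega$.

Fix $\e>0$. Take $L$ so large that Proposition \ref{key} applies and, using \eqref{countS} and \eqref{nT}, that $|\cS|^{3n}=O(T^\e)$. Bounding a sum by its length times its largest term gives
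\[
|\wh{\mu^{(n)}}|^{2\theta}\le|\cS|^{2n}\sum_\omega P(\omega)^{2\theta}|\wh\mu_\omega|^{2\theta},\qquad\text{so}\qquad\int_{-T}^T|\wh{\mu^{(n)}}|^{2\theta}=O(T^{2\e}).
\]
By \eqref{approx}, $|\wh\mu-\wh{\mu^{(n)}}|=O(T^{-1/\theta})$ on $[-T,T]$. Thus also $\int_{-T}^T|\wh\mu|^{2\theta}=O(T^{2\e})$. If $|\wh\mu(\xi)|=O(|\xi|^{-\alpha})$, the integral in the statement is $O(T^{2\e-\alpha(t-2\theta)})$. Since $\e$ is arbitrary, the claim follows.
\end{proof}

\section{A criterion for absolute continuity}\label{secCrit}

Fix a smooth even function $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Delta_0$ be the Fourier multiplier with symbol $\varphi$, and for $j\ge1$ let $\Delta_j$ have symbol $\varphi(2^{-j}\xi)-\varphi(2^{1-j}\xi)$. For $j\ge1$, the symbol is supported in $2^{j-1}\le|\xi|\le2^{j+1}$, and $\Delta_j$ is convolution with $\psi_j(x)=2^j\psi(2^jx)$ for a fixed Schwartz function $\psi$. If $\zeta$ is a measure on $[-R,R]$ of mass at most one, then
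\begin{equation}\label{LP}
\|\Delta_j\zeta\|_1=O(\zeta(\R)),\qquad\|\Delta_j\zeta\|_1=O(\|\Delta_j\zeta\|_2+2^{-j}).
\end{equation}
For the second bound, use Cauchy--Schwarz on $[-R-1,R+1]$ and the decay of $\psi$ outside this interval.

\begin{prop}\label{L1}
Let $\Phi$ be exponentially separated, let $s(\Phi,p)>1$, and suppose that $\Psi(\xi)=O(|\xi|^{-\alpha})$ for some $\alpha>0$. Then $\mu=\mu(\Phi,p)$ satisfies
\begin{equation}\label{besov}
\|\Delta_j\mu\|_1=O(2^{-\beta j})\quad\text{for some }\beta>0.
\end{equation}
\end{prop}

\begin{proof}
Choose a rational $\theta\in[1/2,1)$ with $\theta h>\chi$, and use the notation of Section \ref{secInt}. Set
\[
\e=\frac{\alpha(1-\theta)}2,\qquad\delta=\frac{\e}{C_0\log(1/r_-)}.
\]
Neither number depends on $L$. Fix an even $L$ so large that Proposition \ref{key} holds with this $\e$ and, by Lemma \ref{LLN}, that $P\{\kappa(\sigma)>1\}\le4^{-1/\delta}$.

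Let $j$ be large, $T=2^{j+1}$ and $n=n(L,T)$. Call $\omega\in\cS^n$ \emph{good} if $\kappa(\sigma_b)>1$ for at most $\delta n$ indices $b$. Put
\[
\mu'=\sum_{\omega\text{ good}}P(\omega)\mu_\omega.
\]
A union bound over sets of indices shows that the remaining $\omega$ have total probability at most $2^n4^{-n}=2^{-n}$. By \eqref{LP} and \eqref{nT},
\begin{equation}\label{bad}
\|\Delta_j(\mu^{(n)}-\mu')\|_1=O(T^{-C_0(\log2)/L^2}).
\end{equation}
By \eqref{approx}, and since $A>2$,
\begin{equation}\label{tail}
\|\Delta_j(\mu-\mu^{(n)})\|_1\le\|\psi_j'\|_1\,R\,T^{-A}=O(T^{-1}).
\end{equation}

We now estimate $\wh{\mu'}$ in two ways. Since $\kappa(\sigma)\le r_-^{-L^2}$, every good $\omega$ has $\kappa(\omega)\le r_-^{-\delta nL^2}=O(T^\e)$. As $2\theta\ge1$, convexity and Proposition \ref{key} give
\begin{equation}\label{one}
\int_{-T}^T|\wh{\mu'}|^{2\theta}\le\sum_{\omega\text{ good}}P(\omega)\int_{-T}^T|\wh\mu_\omega|^{2\theta}=O(T^{2\e}).
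\end{equation}
Next, for $|\xi|\le T$ and $b>nL^2/2$, the argument of the cosine in $\phi_b(\xi)$ is $O(T^{-1}r_+^{2(b-1)-nL^2})$. Hence $\prod_{b>nL^2/2}\phi_b(\xi)\ge1/2$ when $T$ is large. By Lemma \ref{major},
\begin{equation}\label{two}
|\wh{\mu'}(\xi)|\le2\Psi(\xi)=O(T^{-\alpha})\qquad(T/4\le|\xi|\le T).
\end{equation}
Combining \eqref{one} and \eqref{two} with Plancherel's theorem,
\[
\|\Delta_j\mu'\|_2^2=O\big(T^{-\alpha(2-2\theta)}T^{2\e}\big)=O(T^{-\alpha(1-\theta)}).
\]
Now \eqref{besov} follows from \eqref{LP}, \eqref{bad} and \eqref{tail}.
\end{proof}

Any decay of the form \eqref{besov} yields the full range of exponents.

\begin{prop}\label{upgrade}
Let $\Phi$ be exponentially separated, let $s(\Phi,p)>1$, and assume that $\mu=\mu(\Phi,p)$ satisfies \eqref{besov}. Then $\mu$ is absolutely continuous and has property {\upshape(ii)}.
\end{prop}

\begin{proof}
The series $\sum_j\Delta_j\mu$ converges in $L^1$, and it converges to $\mu$ as a distribution. So $\mu$ has a density $g$.

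Suppose that \eqref{Sq} holds for $q$. Then it holds for some $q_1>q$. If $I_x\in\mathcal D_j$ contains $x$, then
\[
|\Delta_j\mu(x)|=O\Big(2^j\sum_{k\in\Z}(1+|k|)^{-2}\mu(I_x+k2^{-j})\Big).
\]
By Minkowski's inequality and Theorem \ref{Lq}, for every $\eta>0$,
\[
\|\Delta_j\mu\|_{q_1}^{q_1}=O\Big(2^{j(q_1-1)}\sum_{I\in\mathcal D_j}\mu(I)^{q_1}\Big)=O(2^{\eta j}).
\]
Interpolating with \eqref{besov} by H\"older's inequality, and taking $\eta$ small, we get $\|\Delta_j\mu\|_q=O(2^{-\beta'j})$ for some $\beta'\in(0,1)$. Thus $g\in L^q$. By Bernstein's inequality,
\[
\|g(\cdot+y)-g\|_q=O\Big(\sum_j\min(1,2^j|y|)\,2^{-\beta'j}\Big)=O(|y|^{\beta'}).
\]

Conversely, suppose that $g\in L^q$ and that \eqref{Sq} fails. Self-similarity gives $g=\sum_ig_i$ with $g_i=p_i|r_i|^{-1}g\circ f_i^{-1}$, and
\[
\sum_i\|g_i\|_q^q=\|g\|_q^q\sum_ip_i^q|r_i|^{1-q}\ge\|g\|_q^q.
\]
But $g^q\ge\sum_ig_i^q$, with strict inequality wherever two of the $g_i$ are positive. So the sets $f_i(G)$, where $G=\{g>0\}$, partition $G$ up to null sets. Since $G$ has positive and finite Lebesgue measure, $\sum_i|r_i|=1$. Jensen's inequality then gives $h-\chi=\sum_ip_i\log(|r_i|/p_i)\le0$, a contradiction.
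\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorems \ref{B} and \ref{C}}

In both theorems, (iii) follows from power Fourier decay. Indeed, if $\sum_i(p_i/r_i)^2<1$, then Corollary \ref{Lt} with $t=1$ gives $\int|\wh\mu(\xi)|\,|\xi|^\beta\,d\xi<\infty$ for some $\beta>0$. By Fourier inversion the density is H\"older continuous.

\begin{proof}[Proof of Theorem \ref{B}]
Let $\cE_m$ be the set from Proposition \ref{EK}. If $\mathbf m(\Phi)\notin\cE_m$, then for every $p$ the function $\Psi$ has power decay, and so does $\wh\mu$ by Lemma \ref{major}. When $s(\Phi,p)>1$, Propositions \ref{L1} and \ref{upgrade} give absolute continuity and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Jensen's inequality, $s(\Phi,p)>1$. Corollary \ref{Lt} with $t=2$ shows that $\|\Delta_j\mu\|_2$ decays geometrically. So \eqref{besov} holds by \eqref{LP}, and Proposition \ref{upgrade} applies.
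\end{proof}

\subsection{Proof of Theorem \ref{A} and Corollary \ref{natural}}

We use the following fact \cite[Lemma 6.2]{SS16}: if $F$ is a non-constant real-analytic function on a connected open subset of $\R^\ell$, then
\begin{equation}\label{preimage}
\hdim F^{-1}(Y)\le\ell-1+\hdim Y\qquad\text{for all }Y\subset\R.
\end{equation}
We also need to know that exponential separation is typical. For $\ell=1$ this is due to Hochman \cite{Ho14}. We include a proof for all $\ell$, based on his idea of transversality of finite order.

\begin{lemma}\label{ES}
Under the hypotheses of Theorem \ref{A}, the set of $u$ for which $\Phi_u$ is not exponentially separated has Hausdorff dimension at most $\ell-1$.
\end{lemma}

\begin{proof}
It suffices to work in a closed cube $Q\subset U$. Let $\mathcal F$ be the family of functions $u\mapsto\Pi_u(\iii)-\Pi_u(\jjj)$ with $i_1\ne j_1$. The series defining $\Pi_u(\iii)$ converges uniformly in $\iii$ on a complex neighbourhood of $Q$. Hence $\mathcal F$ is compact in $C^k(Q)$ for every $k$. Each $F\in\mathcal F$ is analytic on $U$ and not identically zero, so it vanishes to finite order at each point. By compactness there are $K$ and $c_0>0$ with
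\begin{equation}\label{order}
\max_{|\mathbf k|\le K}|\partial^{\mathbf k}F(u)|\ge c_0\qquad(F\in\mathcal F,\ u\in Q).
\end{equation}

Let $w\ne w'$ be words of length $n$ with $r_w(u)=r_{w'}(u)$, and let $v$ be their longest common prefix. Evaluating the constant $f_w-f_{w'}$ at $x_1$ gives $f_w(0)-f_{w'}(0)=r_v(u)F(u)$. Here $F$ belongs to a set $\mathcal F_n\subset\mathcal F$ of at most $m^{2n}$ functions, which does not depend on $u$. Also $|r_v(u)|\ge(\min_{i,Q}|r_i|)^n$. So if $\Phi_u$ is not exponentially separated, then for every $\Lambda>0$ and all large $n$ there is $F\in\mathcal F_n$ with $|F(u)|\le e^{-\Lambda n}$.

Fix $a\in(0,1)$ and put $\e_j=\exp(-\Lambda a^jn)$ for $0\le j\le K$. For $u$ and $F$ as above, let $j\le K$ be maximal such that all derivatives of $F$ of order at most $j$ are bounded by $\e_j$ at $u$. For large $n$, \eqref{order} gives $j<K$. Since $\e_{j+1}=\e_j^a>\e_j$, there are a derivative $G$ of $F$ of order $j$ and an index $i$ such that $u$ lies in
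\[
S=\{u'\in Q:\ |G(u')|\le\e,\ |\partial_iG(u')|>\e^a\},\qquad\e=\e_j.
\]
The functions $G$ are bounded in $C^2(Q)$. We can therefore split $Q$ into $O(\e^{-a\ell})$ subcubes so that $|\partial_iG|\ge\e^a/2$ throughout each subcube that meets $S$. Split such a subcube into $O(\e^{1-\ell})$ columns of width at most $\e$, parallel to the $i$-th axis. Within a column, $S$ has diameter $O(\e^{1-a})$. Thus $S$ is covered by $O(\e^{1-\ell-(\ell+1)a})$ cubes of side $\e$.

Let $d=\ell-1+(\ell+2)a$. Summing over $F\in\mathcal F_n$ and over the boundedly many choices of $G$ and $i$, the $d$-th powers of the sides of all these cubes add up to $O(m^{2n}\exp(-\Lambda a^Kn))$. For large $\Lambda$ this is summable in $n$. Hence the set in the statement meets $Q$ in a set of zero $d$-dimensional Hausdorff measure. Now let $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By non-degeneracy, $x_1-x_2$ is not identically zero on $U$. Its zero set $Z$ is closed and nowhere dense, and has dimension at most $\ell-1$. On $U\setminus Z$ the map $u\mapsto\mathbf m(\Phi_u)$ is real-analytic.

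Suppose first that this map is constant. Then the $r_i$ are constant on $U$, and the systems $\Phi_u$, $u\notin Z$, are all affinely conjugate to a single system $\Phi$. If two distinct sequences had the same image under the coding map of $\Phi$, the same would hold for every $\Pi_u$ with $u\notin Z$. By continuity it would hold for all $u\in U$, which is excluded. So the coding map of $\Phi$ is injective; that is, $\Phi$ satisfies the strong separation condition. Then $s(\Phi_u,p)=\hdim\mu(\Phi,p)\le1$ for all $u$ and $p$, and there is nothing to prove.

Otherwise some coordinate $F$ of $\mathbf m(\Phi_u)$ is non-constant. It is a quotient of analytic functions on the connected set $U$, so it is non-constant on every component of $U\setminus Z$. Let $Y\subset\R$ be the projection of $\cE_m$ to that coordinate; then $\hdim Y=0$. Put
\[
E=Z\cup F^{-1}(Y)\cup\{u:\Phi_u\text{ is not exponentially separated}\}.
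\]
By \eqref{preimage} and Lemma \ref{ES}, $\hdim E\le\ell-1$. For $u\notin E$, the system $\Phi_u$ satisfies the hypotheses of Theorem \ref{B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{natural}]
Let $\iii\neq\jjj$ have longest common prefix $v$, followed by the letters $i\ne j$. Then $\Pi_r(\iii)-\Pi_r(\jjj)=r_v(a_i-a_j+O(\max_kr_k))$, which is non-zero for small $r$. So Theorem \ref{A} applies with $U=(0,1)^m$. The natural measure has similarity dimension $s$, and $s>1$ when $\sum_ir_i>1$. In that case the sum in \eqref{Sq} is $\sum_ir_i^{s+(s-1)(q-1)}<1$ for all $q>1$. If $\sum_ir_i^2>1$, then $s>2$, and $\sum_i(p_i/r_i)^2=\sum_ir_i^{2s-2}<1$.
\end{proof}

\end{document}
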